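\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,geometry}
\newcommand\Om{\Omega}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathcal{F}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp inequalities for Steklov eigenvalues]{Sharp inequalities for the first two Steklov eigenvalues in dimensions three to six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant in the inequality $\sigma_k(\Om)|\partial\Om|\le C|\Om|^{1-2/d}$ for the first and the second nontrivial Steklov eigenvalues of an arbitrary bounded Lipschitz set $\Om\subset\R^d$, when $3\le d\le6$. The constants were known for $d=2$ and $d\ge7$. The inequalities hold for Neumann eigenvalues with an arbitrary weight, for which the only optimal sets are the ball and the union of two equal balls. The test maps are obtained by folding across a hyperplane and desingularizing the two centers at independent scales.
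\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge3$ and let $\Om\subset\R^d$ be a bounded, open, Lipschitz set, possibly disconnected. By a \emph{weight} we mean a measure
$$\mu=\beta\,dx|_\Om+\beta'\,d\mathcal H^{d-1}|_{\partial\Om},\qquad \beta,\beta'\ge0\text{ bounded},$$
which gives positive mass to the closure of each component of $\Om$. Its eigenvalues $0=\lambda_0\le\lambda_1\le\dots$ are
$$\lambda_k(\Om,\mu)=\min_{E}\max_{u\in E\setminus\{0\}}\frac{\int_\Om|\nabla u|^2dx}{\int u^2d\mu},$$
where $E$ runs over the $(k+1)$-dimensional subspaces of $H^1(\Om)$ on which the denominator is positive definite. The choice $\beta=0$, $\beta'=1$ gives the Steklov eigenvalues $\sigma_k(\Om)$:
$$\begin{cases}\Delta u=0&\text{in }\Om,\\ \partial_\nu u=\sigma_k(\Om)u&\text{on }\partial\Om.\end{cases}$$
Colbois, El Soufi and Girouard \cite{CEG} proved that the scale invariant quantity
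\begin{equation}\label{quot}
\sigma_k(\Om)\,|\partial\Om|\,|\Om|^{\frac2d-1}
\end{equation}
is bounded by $C(d)k^{2/d}$. Our purpose is to compute its supremum for $k=1,2$ and $3\le d\le6$.

We first review what is known. In the plane, \eqref{quot} is $\sigma_k|\partial\Om|$. For $k=1$, Weinstock \cite{Ws} showed that the disc maximizes it among simply connected sets. Without a topological constraint the supremum is $8\pi k$, by the work of Kokarev \cite{Ko} and of Girouard, Karpukhin and Lagac\'e \cite{GKL}, and it is approached by perforated domains. In higher dimension the ball maximizes $\sigma_1$ under a volume constraint \cite{Br}. Under a perimeter constraint it does so among convex sets \cite{BFNT}, but not in general \cite{FS}.

In \cite{GKL} the maximization of \eqref{quot} in any dimension was linked, by homogenization, to that of weighted Neumann eigenvalues; see also the survey \cite{CGGS}. The closest result to ours is due to Vinokurov \cite{Vi}, who proved that for $k=1,2$ the quantity \eqref{quot} is at most
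\begin{equation}\label{vino}
k^{2/d}\,\frac{d(d-1)}{d-2}\,\omega_d^{2/d},
\end{equation}
$\omega_d$ being the volume of the unit ball. This bound, which comes from the map $x/|x|$, is sharp when $d\ge7$ and is not sharp when $3\le d\le6$. To our knowledge, the best constants in these four dimensions have remained unknown.

They involve the following equation, studied by J\"ager and Kaul \cite{JK}:
\begin{equation}\label{ode}
r^2f''+(d-1)\,(rf'+\sin f\cos f)=0,\qquad f(0)=-\tfrac\pi2,\quad f'(0)>0.
\end{equation}
Its solution is unique up to dilation. If $3\le d\le6$, it increases up to a first maximum $\delta=\delta_d\in(0,\pi/2)$. We put
$$C_d=\frac{d(d-1)}{d-2}\,\omega_d^{2/d}\cos^2\delta_d.$$
Our main result is the following.

\begin{theorem}\label{T1}
Let $3\le d\le6$. For every bounded, open, Lipschitz set $\Om\subset\R^d$ and every weight $\mu$,
$$\lambda_2(\Om,\mu)\,\mu(\overline\Om)\le2^{2/d}C_d\,|\Om|^{1-2/d}.$$
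Equality holds for some weight if and only if $\Om$ is the disjoint union of two equal balls.
\end{theorem}

Applied to two copies of the same set, it also settles the case of the first eigenvalue.

\begin{theorem}\label{T2}
Under the same hypotheses,
$$\lambda_1(\Om,\mu)\,\mu(\overline\Om)\le C_d\,|\Om|^{1-2/d}.$$
Equality holds for some weight if and only if $\Om$ is a ball.
\end{theorem}

For the Steklov problem we obtain the announced statement.

\begin{corollary}\label{C3}
Let $3\le d\le6$ and $k\in\{1,2\}$. Every bounded, open, Lipschitz set $\Om\subset\R^d$ satisfies
$$\sigma_k(\Om)\,|\partial\Om|<k^{2/d}C_d\,|\Om|^{1-2/d}.$$
The constant cannot be lowered, even among smooth connected sets.
\end{corollary}

The proof follows the strategy used by Bucur, Martinet and Nahon \cite{BMN} for Neumann eigenvalues on the sphere. One folds a radial field across a hyperplane, selects the hyperplane and the center \emph{simultaneously} by counting zeroes of a symmetric field along a homotopy, and concludes by mass transplantation. Folding originates in \cite{Na,GNP}, and was combined with Weinberger's method \cite{We} by Bucur and Henrot \cite{BH}. The role of harmonic maps in weighted eigenvalue problems for $d\ge3$ was brought out in \cite{KS2}.

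Two difficulties are specific to our problem. First, the optimal map has $d+1$ components, so that there are $2d+2$ orthogonality conditions, while a hyperplane, a center and a scale provide only $2d+1$ parameters. We give each of the two centers its own scale, and we replace the orthogonality of the last component by a nodal argument in the spirit of the Knaster--Kuratowski--Mazurkiewicz lemma. It is essential here that the count of \cite{BMN} needs no uniqueness of the center of mass. Second, the resulting map is no longer symmetric across the hyperplane. This creates an interaction term, which has to be absorbed without any loss.

Section \ref{S2} contains the construction of the test maps and the topological argument. Theorem \ref{T1} is proved in Section \ref{S3}, and its consequences in Section \ref{S4}. Section \ref{S5} collects some comments. Three elementary inequalities are checked in the appendix.

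\section{Topological results}\label{S2}

\noindent{\bf Notations.} From now on $3\le d\le6$. We write
$$a=d-2,\qquad b=d-1,\qquad S=\sin\delta,\qquad c=b\cos^2\delta,\qquad dm=\frac{dx}{d\,\omega_d},$$
and $t_\pm=\max\{\pm t,0\}$. Thus $dm=r^{d-1}dr$ for radial functions. For $w\ne0$, $R_w$ is the reflection across $w^\perp$. For points $p,q$ we set $r_p=|x-p|$, $r_q=|x-q|$ and
$$W_p=r_p^{-2},\qquad W_q=r_q^{-2},\qquad W=\max\{W_p,W_q\}.$$

\medskip
\noindent{\bf The profile.} With a dot denoting $r\frac d{dr}$, equation \eqref{ode} reads $\ddot f+a\dot f+b\sin f\cos f=0$. Hence
\begin{equation}\label{diss}
(\dot f^2-b\cos^2f)^{\textstyle\cdot}=-2a\dot f^2.
\end{equation}
It follows that $|f|<\pi/2$ for $r>0$ and that $(f,\dot f)\to(0,0)$ as $r\to\infty$. This equilibrium is a focus, because $a^2<4b$. Moreover $r^a\dot f$ increases as long as $f<0$. So $f$ crosses $0$ and then reaches its first maximum $\delta$, as recalled above (see \cite{JK}).

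We normalize $f$ by $f(1)=0$, and we set $v=f'(1)$. We call $L>1$ the point of the first maximum, and we \emph{redefine $f$ to be equal to $\delta$ on $[L,\infty)$}.

\begin{lemma}\label{prof}
The following properties hold.
\begin{enumerate}
\item[(i)] $\int_0^r(\dot f^2+b\cos^2f)\,s^{a-1}ds=\frac{r^a}a\,(b\cos^2f(r)-\dot f(r)^2)$ for all $r>0$.
\item[(ii)] $0\le b\,(S^2-\sin^2f)\le\dot f^2$ on $[1,\infty)$.
\item[(iii)] $\cos f(r)\ge r$ on $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identity \eqref{diss} remains true for $r\ge L$. It gives (i) by differentiation. It also gives $\dot f^2-b\cos^2f\ge-c$, which is (ii).

On $(0,1]$, regard $\dot f$ as a function $Y$ of $\theta=f+\frac\pi2\in(0,\frac\pi2]$. Then $Y'=-a+b\sin\theta\cos\theta/Y$ and $Y(0^+)=0$. We claim that
\begin{equation}\label{comp}
Z>0\text{ and }Z(Z'+a)\ge b\sin\theta\cos\theta\text{ on }(0,\tfrac\pi2]\quad\Longrightarrow\quad Y\le Z.
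\end{equation}
Indeed $(Y-Z)'\le0$ wherever $Y>Z$. A positive value of $Y-Z$ would therefore persist down to $\theta=0$, which is impossible. The choice $Z=\sin\theta$ gives $\dot f\le\cos f$. So $r^{-1}\cos f$ is nonincreasing on $(0,1]$, and (iii) follows.
\end{proof}

\noindent{\bf The test maps.} Let $\Delta$ be the triangle of all $y=(y_0,y_1,y_2)$ with $y_i\ge0$ and $\sum y_i=1$. Given a unit vector $n$, a number $\tau\ge0$, a point $q\in\R^d$ and $y\in\Delta$, define
$$F(x)=x-2(x\cdot n-\tau)_+n,\qquad h=\tau-q\cdot n,\qquad p=q+2hn,\qquad\eta=\frac{F-q}{|F-q|}.$$
If $h\ge0$, then $|F-q|=\min\{r_p,r_q\}$ and $|\nabla\eta|^2=bW$ a.e. Next, put $\zeta(h)=\min\{1,2h_+^a\}$ and define $\alpha,z_1,z_2\ge0$ by
$$\alpha=\min\{1,2y_0\},\qquad z_i^a=\frac{\zeta(h)\,y_i}{\max\{1/2,\,y_1+y_2\}}\quad(i=1,2).$$
Since $z_1^a+z_2^a\le\zeta(h)$ and $a\ge1$, we have
\begin{equation}\label{zz}
z_i\le1,\qquad z_1+z_2\le2h_+,\qquad z_1^a+z_2^a=\zeta(h)\ \text{ if }\alpha<1.
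\end{equation}
In particular the balls $B(p,z_1)$ and $B(q,z_2)$, which we call the \emph{cores}, are disjoint. Let
$$g_p=f(r_p/z_1),\qquad g_q=f(r_q/z_2),\qquad\psi=\min\{g_p,g_q\},$$
with the convention $f(\cdot/0)\equiv\delta$. Finally let
$$\varphi_0=\sqrt\alpha\,(\sin\psi)_+,\qquad\varphi_1=(\sin g_p)_-,\qquad\varphi_2=(\sin g_q)_-,$$
$$V=(1-\varphi_0^2-\varphi_1^2-\varphi_2^2)^{1/2}\,\eta,\qquad\Phi=(V,\varphi_0,\varphi_1,\varphi_2).$$
Then $\Phi\in H^1(\Om;\R^{d+3})$ and $|\Phi|=1$. At each point at most one of the $\varphi_i$ is nonzero, and $\varphi_i\equiv0$ if $y_i=0$. Because $d\ge3$, the functions $g_p,g_q$, and hence the $\varphi_i$, depend continuously on the parameters in $H^1(\Om)$, also when a core shrinks to a point.

\medskip
\noindent{\bf Counting zeroes.} Let $P=\overline{B(0,1)}\times\overline{B(0,M)}\times\Delta$, with points $(w,q,y)$, and let $\Pi=\{G\in\R^3:G_0+G_1+G_2=0\}$. A star denotes the exchange of the entries of index $1$ and $2$. The next lemma is the count of \cite{BMN}, performed on the quotient by the involution and with two more variables. Related degree lemmas appear in \cite{Pe,KS1}.

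\begin{lemma}\label{top}
Let $\F=(\F_0,\F_1,G):P\to\R^d\times\R^d\times\Pi$ be continuous. Assume that
\begin{enumerate}
\item[(i)] $\F(-w,R_wq,y^*)=(R_w\F_0,R_w\F_1,G^*)(w,q,y)$ when $|w|=1$;
\item[(ii)] $\F_0\cdot q\le0$ when $|q|=M$, and $G_i\le0$ when $y_i=0$.
\end{enumerate}
Then $\F$ has a zero.
\end{lemma}

\begin{proof}
The map $(w,q,y)\mapsto(-w,R_wq,y^*)$ is a smooth involution of the face $\{|w|=1\}$ without fixed points. Gluing this face to itself, we get a compact manifold with corners $N$ of dimension $2d+2$. Its boundary consists of the faces in (ii). The maps satisfying (i) are the sections of a vector bundle of rank $2d+2$ over $N$.

To a section without zeroes on $\partial N$ one associates the parity of the number of zeroes of a nearby transversal section. This parity is invariant under homotopies without zeroes on $\partial N$ \cite[Ch.~5]{Hi}. The map
$$\widehat\F(w,q,y)=\big(-q,\ w,\ y-(\tfrac13,\tfrac13,\tfrac13)\big)$$
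satisfies (i), since $R_ww=-w$, and it satisfies (ii) with strict inequalities. It has exactly one zero, which is nondegenerate. If $\F$ had no zero, the homotopy $(1-t)\F+t\widehat\F$ would never vanish on $\partial N$, and it would join an even section to an odd one.
\end{proof}

We can now select the test map.

\begin{theorem}\label{sel}
For every $\Om$ and $\mu$ there are parameters with $h\ge0$ such that
$$\lambda_2(\Om,\mu)\,\mu(\overline\Om)\le\int_\Om|\nabla\Phi|^2dx.$$
\end{theorem}

\begin{proof}
Let $Q(u)=\int_\Om|\nabla u|^2dx-\lambda_2\int u^2d\mu$. Let $u_1$ be an eigenfunction for $\lambda_1$, orthogonal to $1$ in $L^2(\mu)$. Choose $M$ with $\overline\Om\subset B(0,M)$, and let $T=2M+L$. To $(w,q,y)\in P$ we associate the test map with $n=w/|w|$ and $\tau=T(1-|w|)$.

For $\tau=T$ we have $h\ge M+L$, so that $\zeta(h)=1$. Also $F(x)=x$ and $r_p\ge2L$ on $\overline\Om$. The restriction of $\Phi$ to $\overline\Om$ is then independent of $n$, so it is well defined at $w=0$. Set $N_i=Q(\varphi_i)_-$ and
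$$\F_0=\int V\,d\mu,\qquad\F_1=\int u_1V\,d\mu,\qquad G_i=N_i-\tfrac13(N_0+N_1+N_2).$$
The map $G$ is continuous by the $H^1$ continuity of the $\varphi_i$. The maps $\F_0,\F_1$ are continuous by dominated convergence, since $\mu$ has no atoms.

If $|w|=1$, then $p=R_wq$. The involution preserves $h$, exchanges $(p,z_1)$ with $(q,z_2)$ and replaces $F$ by $R_wF$. It therefore fixes $\varphi_0$, exchanges $\varphi_1$ with $\varphi_2$ and replaces $V$ by $R_wV$. This gives hypothesis (i) of Lemma \ref{top}. Hypothesis (ii) holds because $|F(x)|\le|x|<M$ on $\overline\Om$, and because $N_i=0$ if $y_i=0$.

Consider a zero of $\F$. If $h<0$, then $V$ is a positive multiple of $\eta$ and $\eta\cdot n<0$, which contradicts $\F_0=0$. So $h\ge0$. The components of $V$ are orthogonal to $1$ and $u_1$, hence $Q(V_j)\ge0$. Moreover $N_0=N_1=N_2$. If this common value were positive, $Q$ would be negative definite on the three-dimensional space spanned by the $\varphi_i$, against the definition of $\lambda_2$. Thus $Q(\varphi_i)\ge0$ for $i=0,1,2$. We sum these $d+3$ inequalities and use $|\Phi|=1$.
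\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

Let $h=|p-q|/2\ge0$, and let $H_p$ and $H_q$ be the two half-spaces separated by the folding hyperplane, with $p\in\overline{H_p}$ and $q\in\overline{H_q}$. Integrals with no specified domain are over $\R^d$. We define
$$J=\int(W_q-1)_+dm=\frac1a-\frac1d,\qquad D(h)=\int_{H_p}(W_q-1)_+dm.$$
Then $D(h)=0$ exactly when $h\ge1$, and
\begin{equation}\label{JD}
\int(W-1)_+dm=2J-2D(h).
\end{equation}
The following inequalities are proved in the appendix.

\begin{lemma}\label{num}
Let $A=12$ if $d=3$, and $A=100$ if $d=4,5,6$. Then:
\begin{enumerate}
\item[(a)] $c>AbS^2$;
\item[(b)] $ab\,D(h)+\frac12v^2\zeta(h)>bS^2$ for all $h\ge0$;
\item[(c)] for all $h,s>0$,
$$\int_{B(q,s)}(W-W_q)\,dm\le2A\,D(h)+\int_{H_q\cap\{1<r_q<s\}}\min\{2W_q,A(1-W_q)\}\,dm.$$
\end{enumerate}
\end{lemma}

By scaling we assume $|\Om|=2\omega_d$, that is, $m(\Om)=2/d$. In view of Theorem \ref{sel}, the inequality of Theorem \ref{T1} follows from
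\begin{equation}\label{goal}
\int_\Om|\nabla\Phi|^2dm\le\frac{2c}a,
\end{equation}
which we prove for all parameters with $h\ge0$.

Keeping the cores fixed, let $e_\alpha=|\nabla\Phi|^2$. In the cores, $e_\alpha=|\nabla\psi|^2+bW\cos^2\psi$ does not depend on $\alpha$. Outside the cores,
$$e_\alpha=\frac{\alpha\cos^2\psi}{1-\alpha\sin^2\psi}\,|\nabla\psi|^2+bW(1-\alpha\sin^2\psi).$$
Therefore
\begin{equation}\label{conv}
e_\alpha\le\alpha e_1+(1-\alpha)e_0.
\end{equation}
We estimate $e_0$ and $e_1$ by mass transplantation, in the form
\begin{equation}\label{bath}
\int_\Om e\,dm\le\frac{2\ell}d+\int(e-\ell)_+dm\qquad(\ell>0).
\end{equation}

\medskip
\noindent{\bf The density $e_0$.} It is needed only if $\alpha<1$, and then $z_1^a+z_2^a=\zeta(h)$. Outside the cores $e_0=bW$. In the core of $q$ we have $W\ge W_q\ge1$, and $e_0\ge bz_2^{-2}\ge b$ by Lemma \ref{prof}(iii). By Lemma \ref{prof}(i) at $r=1$,
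$$\int_{B(q,z_2)}(e_0-bW)\,dm\le\int_{B(q,z_2)}\big(|\nabla g_q|^2-bW_q\sin^2g_q\big)\,dm=-\frac{v^2z_2^a}a.$$
The same holds for $p$. Using \eqref{bath} with $\ell=b$, then \eqref{JD} and Lemma \ref{num}(b), we find
\begin{equation}\label{e0}
\int_\Om e_0\,dm\le\frac{2b}a-2bD(h)-\frac{v^2\zeta(h)}a<\frac{2b(1-S^2)}a=\frac{2c}a.
\end{equation}

\medskip
\noindent{\bf The density $e_1$ with one core.} Set
$$\tilde e=|\nabla g_q|^2+bW\cos^2g_q,\qquad e_q=|\nabla g_q|^2+bW_q\cos^2g_q,$$
and define $e_p$ like $e_q$. We claim that
\begin{equation}\label{one}
\int(e_q-c)_+dm\le cJ,\qquad\int(\tilde e-c)_+dm\le2cJ-2(c-AbS^2)D(h).
\end{equation}
The first inequality then also holds for $e_p$. If $z_2=0$, both are clear from \eqref{JD}.

Let $z_2>0$. Put $\sigma=S^2-\sin^2g_q$ and $X=\tilde e-cW$. These functions vanish outside $B(q,Lz_2)$, and
$$X=|\nabla g_q|^2+b\sigma W=(e_q-cW_q)+b\sigma(W-W_q).$$
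By Lemma \ref{prof}(i) at $r=L$, the function $e_q-cW_q$ has integral zero. By Lemma \ref{prof}(ii) and (iii),
\begin{equation}\label{low}
X\ge2b\sigma W_q\ge0\ \text{ outside }B(q,z_2),\qquad\tilde e\ge b>c\ \text{ in }B(q,z_2).
\end{equation}
So $(\tilde e-c)_+=c(W-1)+X$ on $\{W\ge1\}$. On $\{W<1\}$, which does not meet the core, $(\tilde e-c)_+=X-\min\{X,c(1-W)\}$. Consequently,
\begin{equation}\label{ident}
\begin{split}
\int(\tilde e-c)_+dm={}&c\int(W-1)_+dm+b\int\sigma\,(W-W_q)\,dm\\
&-\int_{\{W<1\}}\min\{X,c(1-W)\}\,dm.
\end{split}
\end{equation}
The same computation with $W_q$ in place of $W$ gives the first inequality in \eqref{one}.

For the second one we must absorb the middle term of \eqref{ident}. The radial function $\sigma$ is at most $S^2$ in the core, and it decreases from $S^2$ to $0$ on $[z_2,Lz_2]$. There is thus a probability measure $\nu$ on this interval such that
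$$\sigma\le S^2\int1_{\{r_q<s\}}\,d\nu(s),\qquad\text{with equality outside the core.}$$
On $H_q\cap\{r_q>1\}$ we have $W=W_q<1$ and $c\ge Ab\sigma$. Hence, by \eqref{low},
$$\min\{X,c(1-W)\}\ge b\sigma\min\{2W_q,A(1-W_q)\}$$
on this set. We integrate Lemma \ref{num}(c) against $bS^2d\nu(s)$. This shows that the last two terms of \eqref{ident} add up to at most $2AbS^2D(h)$. Together with \eqref{JD}, this proves \eqref{one}.

\medskip
\noindent{\bf The density $e_1$ with two cores.} By symmetry we may assume $z_1\le z_2$. Then $z_1\le h$, so that the core of $p$ lies in $H_p$, and $g_q\le g_p$ on $H_q$. We claim that, almost everywhere,
\begin{equation}\label{two}
(e_1-c)_+\le(\tilde e-c)_++(e_p-c)_+-c(W_p-1)_+.
\end{equation}
\begin{itemize}
\item Where $g_q\le g_p$, we have $e_1=\tilde e$ a.e. Such a point is not in the core of $p$, since it would then belong to both cores. So $e_p\ge cW_p$, and \eqref{two} holds.
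\item Where $g_p<g_q$, the point is in $H_p$, so that $W=W_p$ and $e_1=e_p$. It is not in the core of $q$, for the same reason as above. So $\tilde e\ge cW_p$, and \eqref{two} holds again.
\end{itemize}
Integrating \eqref{two}, and using \eqref{one} and \eqref{bath} with $\ell=c$, we obtain
\begin{equation}\label{e1}
\int_\Om e_1\,dm\le\frac{2c}a-2(c-AbS^2)D(h).
\end{equation}
Now \eqref{goal} follows from \eqref{conv}, \eqref{e0}, \eqref{e1} and Lemma \ref{num}(a).

\medskip
\noindent{\bf The case of equality.} If equality holds in Theorem \ref{T1}, then $\alpha=1$ by \eqref{e0}, and $h\ge1$ by \eqref{e1}. The balls $B(p,1)$ and $B(q,1)$ are then disjoint, and $e_1>c$ a.e.\ on them by Lemma \ref{prof}(iii). Equality in \eqref{bath} forces $\Om$ to contain both balls, up to a null set. Since $|\Om|=2\omega_d$, it is their union.

Conversely, on $B=B(0,L)$ consider
$$U=\Big(\cos f(r)\,\frac xr,\ \sin f(r)\Big),\qquad\beta_*=|\nabla U|^2.$$
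The function $\beta_*$ is continuous and positive on $\overline B$. Equation \eqref{ode} and $f'(L)=0$ give $-\Delta U=\beta_*U$ in $B$ and $\partial_\nu U=0$ on $\partial B$. We separate variables. The function $\sin f$ changes sign exactly once, so it is the first nonconstant radial eigenfunction. The function $\cos f$ is positive on $(0,L]$, so $1$ is the lowest eigenvalue for spherical harmonics of degree one. Higher degrees give larger eigenvalues. With Lemma \ref{prof}(i), this yields
\begin{equation}\label{ball}
\lambda_1(B,\beta_*dx)=1,\qquad\int_B\beta_*\,dx=d\,\omega_d\,\frac{cL^a}a=C_d|B|^{1-2/d}.
\end{equation}
Two disjoint copies of this weighted ball have $\lambda_2=1$ and realize the equality. \qed

\section{Proof of Theorem \ref{T2} and of Corollary \ref{C3}}\label{S4}

\begin{proof}[Proof of Theorem \ref{T2}]
We use the doubling argument of \cite{BMN}. Let $\Om'$ be the union of $\Om$ and a distant translate of it, each carrying the weight $\mu$. The second nontrivial eigenvalue of $\Om'$ is $\lambda_1(\Om,\mu)$. Theorem \ref{T1} gives
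$$2\lambda_1(\Om,\mu)\,\mu(\overline\Om)\le2^{2/d}C_d\,(2|\Om|)^{1-2/d}=2C_d\,|\Om|^{1-2/d}.$$
In case of equality $\Om'$ consists of two balls, so $\Om$ is a ball. The converse is \eqref{ball}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
The weak inequality is a special case of Theorems \ref{T1} and \ref{T2}. Equality would require $\Om$ to consist of $k$ equal balls. For such a set \eqref{quot} equals $k^{2/d}d\,\omega_d^{2/d}$. This is smaller than $k^{2/d}C_d$, because $c>a$ by Lemma \ref{num}(a).

For the optimality we use the homogenization theorem of \cite{GKL}. It states that if $\Om$ is smooth, bounded and connected, and $\beta$ is continuous and positive on $\overline\Om$, then there are smooth connected perforated domains $\Om_\varepsilon\subset\Om$ such that, for every $k$,
$$\sigma_k(\Om_\varepsilon)\,|\partial\Om_\varepsilon|\,|\Om_\varepsilon|^{\frac2d-1}\longrightarrow\lambda_k(\Om,\beta\,dx)\,|\Om|^{\frac2d-1}\int_\Om\beta\,dx.$$
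For $k=1$ we apply it to $(B,\beta_*)$.

For $k=2$, take a smooth connected $\Om$ containing two disjoint copies of $B$, with $|\Om|$ arbitrarily close to $2|B|$. Let $\beta$ equal $\beta_*$ on each copy and $0$ elsewhere. By \eqref{ball}, $\int_\Om|\nabla u|^2\ge\int_\Om\beta u^2$ whenever $\beta u$ has integral zero on each copy. Hence $\lambda_2(\Om,\beta\,dx)\ge1$. Finally we approximate $\beta$ in $L^{d/2}(\Om)$ by positive continuous functions. By the Sobolev inequality, the forms $\int\beta u^2$ converge in norm on $H^1(\Om)$, and so the eigenvalues converge.
\end{proof}

\section{Further remarks and open questions}\label{S5}

\noindent{\bf The role of the dimension.} For $d\ge7$ the equilibrium of \eqref{ode} is a node, and $f$ increases to $0$ without crossing it. The formula for $C_d$ with $\delta=0$ is then \eqref{vino}. Together with \cite{GKL,Vi}, Corollary \ref{C3} thus gives the supremum of \eqref{quot} for $k=1,2$ in every dimension.

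\begin{remark}\rm
Let $\beta\ge0$ be bounded and $k\in\{1,2\}$. Theorems \ref{T1} and \ref{T2} show that the Neumann operator $-\Delta-\beta$ on a connected set $\Om$ has at least $k+1$ negative eigenvalues as soon as $\int_\Om\beta>k^{2/d}C_d|\Om|^{1-2/d}$. This threshold is optimal.
\end{remark}

We leave two questions open.

\medskip
\noindent{\bf [Q1.]} {\it What is the supremum of \eqref{quot} for $k=3$?} Unions of $k$ equal balls cannot be optimal for all $k$ in the weighted problem when $d=4,5,6$. Indeed $C_d$ is then smaller than the Weyl constant $4\pi^2\omega_d^{-2/d}$.

\medskip
\noindent{\bf [Q2.]} {\it Do Theorems \ref{T1} and \ref{T2} have analogues in hyperbolic space?} Reflections are available there, but our energy estimate uses the invariance of \eqref{ode} under dilations.

\section{Appendix - proof of Lemma \ref{num}}

\noindent{\bf Proof of (a).} We apply \eqref{comp} with $Z=\theta-\kappa\theta^3$. Put $x=\theta^2<5/2$ and use
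$$\sin2\theta\le2\theta-\tfrac43\theta^3+\tfrac4{15}\theta^5-\tfrac8{315}\theta^7+\tfrac4{2835}\theta^9.$$
For $d=3$ and $\kappa=1/4$, and for $d=4$ and $\kappa=0.32$, we get respectively
\begin{align*}
Z(Z'+1)-\sin2\theta&\ge\theta^3(0.083-0.08x+0.021x^2),\\
Z(Z'+2)-\tfrac32\sin2\theta&\ge\theta^3(0.08-0.093x+0.032x^2).
\end{align*}
Both discriminants are negative. The second choice also works for $d=5,6$, because $Z\ge\theta\cos\theta\ge\sin\theta\cos\theta$. Evaluating at $\theta=\pi/2$ gives
\begin{equation}\label{vv}
v^2<0.363\quad(d=3),\qquad v^2<0.11\quad(d=4,5,6).
\end{equation}

On $[1,L)$, regard $\dot f$ as a positive function of $\xi=\sin f\in[0,S)$. It satisfies
$$\frac{d\dot f}{d\xi}=-\frac a{\cos f}-\frac{b\xi}{\dot f}\le-a-\frac{b\xi}{\dot f}.$$
Equality would correspond to the linear oscillator $\ddot\xi+a\dot\xi+b\xi=0$ with $\xi(0)=0$ and $\dot\xi(0)=v$. By comparison, $S$ is at most the first maximum of this oscillator. With $\gamma=\sqrt{b-a^2/4}$, this means
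\begin{equation}\label{over}
bS^2\le\vartheta_dv^2,\qquad\vartheta_d=\exp\Big(-\frac a\gamma\arctan\frac{2\gamma}a\Big).
\end{equation}
Here $\vartheta_3<0.41$, $\vartheta_4<0.26$ and $\vartheta_5,\vartheta_6<0.195$. By \eqref{vv}, $S^2<1/13$ for $d=3$ and $S^2<1/101$ for $d\ge4$. This is (a).

\medskip
\noindent{\bf Proof of (b).} We need lower bounds for $D$ on $[0,1]$. For $d=3$, polar coordinates give
\begin{equation}\label{D3}
D(h)=\frac12\int_h^1\Big(1-\frac hr\Big)(1-r^2)\,dr\ge\int_h^1(r-h)(1-r)\,dr=\frac{(1-h)^3}6.
\end{equation}
For $d\ge4$, let $\xi=(x-q)\cdot n$ and let $\rho$ be the distance to the axis $q+\R n$. Then $dm=\kappa_d\,\rho^{d-2}d\rho\,d\xi$, with $\kappa_4=\frac2\pi$, $\kappa_5=\frac34$ and $\kappa_6=\frac8{3\pi}$. Since $W_q-1\ge1-r_q^2$,
\begin{equation}\label{D4}
D(h)\ge\frac{2\kappa_d}{d^2-1}\int_h^1\xi\,(1-\xi^2)^{\frac{d+1}2}d\xi=\frac{2\kappa_d\,(1-h^2)^{\frac{d+3}2}}{(d^2-1)(d+3)}.
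\end{equation}

By \eqref{over}, $v^2>2bS^2$, so (b) holds if $\zeta(h)=1$. Assume that $\zeta(h)=2h^a<1$.

If $d=3$, then $h<1/2$ and \eqref{D3} gives $D(h)\ge(1-2h)/12$. Hence
$$2D(h)+v^2h>2S^2(1-2h)+4S^2h=2S^2.$$

If $d\ge4$, put $x=h^2$. By \eqref{D4} and \eqref{vv},
$$ab\,D(h)\ge0.0727\,(1-x)^{9/2}\ge0.66\,v^2(1-x)^{9/2}.$$
The tangent line at $x=1/3$ shows that $(1-x)^{9/2}\ge\frac12-1.1x$. Therefore
$$ab\,D(h)+v^2h^a\ge v^2(0.33-0.726x+x^{a/2}).$$
The last factor is at least $0.33$ if $d=4$. It is at least $0.33-0.363^2>0.198$ if $d=5,6$. In each case it exceeds $\vartheta_d$, and (b) follows from \eqref{over}.

\medskip
\noindent{\bf Proof of (c) for $d=3$.} Call $K(s)$ the left-hand side. It is nondecreasing in $s$ and vanishes for $s\le h$. We may thus assume $s\ge1$ and $u=h/s<1$. Then $K(s)=s\,k(u)$, where
\begin{align*}
k(u)&=\int_u^1\Big[\frac r{4u}\log\frac r{|r-2u|}-\frac12\Big(1-\frac ur\Big)\Big]dr\\
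&=\frac{4u^2-1}{8u}\log|1-2u|-\frac{1-u}4-u\log u.
\end{align*}
For $r\le s$, the half-space $H_q$ contains at least a fraction $(1+u)/2$ of the sphere $\{r_q=r\}$. With \eqref{D3}, the right-hand side of (c) is therefore at least
$$4(1-h)_+^3+(1+u)\int_0^{s-1}\min\{1,12x\}\,dx.$$
Let $t\ge0$ satisfy $12t^2\le1+u$. The first term is at least $12t^2(1-h)-8t^3$. The second one is at least $12t^2(s-1)-6t^4/(1+u)$. Since $s-h=s(1-u)$ and $s\ge1$, it suffices to find such a $t$ with
\begin{equation}\label{kk}
k(u)\le12t^2(1-u)-8t^3-\frac{6t^4}{1+u}.
\end{equation}

If $u\le1/2$, take $12t^2=1+u$. The right-hand side of \eqref{kk} is
$$(1+u)\big(1-u-\tfrac23t-\tfrac1{24}\big)\ge(1+u)(0.72-u).$$
Put $x=\sqrt{1-2u}\in[0,1]$. From $-\log(1-2u)\le2u/x$ and $-u\log u\le1/e$ we get
$$k(u)\le\frac{(2-x^2)x}4-\frac{1+x^2}8+\frac1e.$$
Consequently
$$4\big[(1+u)(0.72-u)-k(u)\big]\ge0.348-2x+3.06x^2+x^3-x^4\ge0.348-2x+3x^2>0.$$

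If $u\ge1/2$, put $\ell=1-u$ and take $t=2\ell/3$. The right-hand side of \eqref{kk} is at least $\frac{80}{27}\ell^3-\frac{64}{81}\ell^4\ge2\ell^3$. On the other hand,
$$8u\,k(u)=\sum_{j\ge3}\frac{2^{j+1}(j-3)+16}{j(j-1)(j-2)}\,\ell^j.$$
So $k(u)/\ell^3$ increases with $\ell$, and it is at most $8k(1/2)=4\log2-1<2$. This proves \eqref{kk}.

\medskip
\noindent{\bf Proof of (c) for $d\ge4$.} In these dimensions $|x|^{-2}$ is superharmonic. The mean of $W_p$ over the sphere $\{r_q=r\}$ is then a superharmonic function of $p$, radial about $q$, and so it is at most $r^{-2}$. For $r^2\ge1.02$ the minimum in (c) is $2W_q$, and $H_q$ contains at least half of the sphere. Thus, for $s^2\ge1.02$, the right-hand side of (c) grows at least as fast as $K(s)$. We may assume $1\le s^2\le1.02$. The minimum is then $100(1-W_q)$.

Suppose that $h<0.7$. Then $s^2-h^2\le1.04\,(1-h^2)$ and $(1-h^2)^2(1+h)>0.44$. From $W_p\le\rho^{-2}$ we get
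$$K(s)\le\frac{\kappa_d}{d-3}\int_h^s(s^2-\xi^2)^{\frac{d-3}2}d\xi\le\frac{\kappa_d\,(s^2-h^2)^{\frac{d-1}2}}{(d-3)(1+h)}.$$
By \eqref{D4},
$$\frac{K(s)}{D(h)}\le\frac{(d^2-1)(d+3)}{2(d-3)}\cdot\frac{1.04^{5/2}}{0.44}\le\frac{52.5\cdot1.11}{0.44}<200.$$

Suppose now that $h\ge0.7$. We compare the two sides of (c) on each line parallel to $n$. Let $\ell_s=\sqrt{s^2-\rho^2}$. Only the lines with $\ell_s>h$ contribute to $K(s)$, and on them $\ell_1>0.68$. For $h<\xi<\ell_s$ we have $r_q\ge h$ and $r_p\ge2h-s>0.39$. Hence
$$W-W_q=4h(\xi-h)W_pW_q\le40(\xi-h).$$
The contribution of the line to $K(s)$ is thus at most
$$20(\ell_s-h)^2\le40(\ell_1-h)_+^2+40(\ell_s-\ell_1)^2.$$
Since $W_q-1\ge\ell_1^2-\xi^2$, its contribution to $200D(h)$ is at least
$$200h(\ell_1-h)_+^2\ge140(\ell_1-h)_+^2.$$
Finally, the segment $-\ell_s<\xi<-\ell_1$ lies in $H_q$. It contributes to the last integral in (c) at least
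$$\frac{100}{1.02}\,\ell_1(\ell_s-\ell_1)^2\ge66(\ell_s-\ell_1)^2.$$
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Br} F. Brock, An isoperimetric inequality for eigenvalues of the Stekloff problem, \emph{Z. Angew. Math. Mech.} 81 (2001).

\bibitem{BFNT} D. Bucur, V. Ferone, C. Nitsch and C. Trombetti, Weinstock inequality in higher dimensions, \emph{J. Differential Geom.} 118 (2021).

\bibitem{BH} D. Bucur and A. Henrot, Maximization of the second non-trivial Neumann eigenvalue, \emph{Acta Math.} 222 (2019).

\bibitem{BMN} D. Bucur, E. Martinet and M. Nahon, Sharp inequalities for Neumann eigenvalues on the sphere, arXiv:2208.11413.

\bibitem{CEG} B. Colbois, A. El Soufi and A. Girouard, Isoperimetric control of the Steklov spectrum, \emph{J. Funct. Anal.} 261 (2011).

\bibitem{CGGS} B. Colbois, A. Girouard, C. Gordon and D. Sher, Some recent developments on the Steklov eigenvalue problem, \emph{Rev. Mat. Complut.} 37 (2024).

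\bibitem{FS} A. Fraser and R. Schoen, Shape optimization for the Steklov problem in higher dimensions, \emph{Adv. Math.} 348 (2019).

\bibitem{GKL} A. Girouard, M. Karpukhin and J. Lagac\'e, Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems, \emph{Geom. Funct. Anal.} 31 (2021).

\bibitem{GNP} A. Girouard, N. Nadirashvili and I. Polterovich, Maximization of the second positive Neumann eigenvalue for planar domains, \emph{J. Differential Geom.} 83 (2009).

\bibitem{Hi} M. W. Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem{JK} W. J\"ager and H. Kaul, Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems, \emph{J. Reine Angew. Math.} 343 (1983).

\bibitem{KS1} M. Karpukhin and D. Stern, Min-max harmonic maps and a new characterization of conformal eigenvalues, \emph{J. Eur. Math. Soc.} 26 (2024).

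\bibitem{KS2} M. Karpukhin and D. Stern, Existence of harmonic maps and eigenvalue optimization in higher dimensions, \emph{Invent. Math.} 236 (2024).

\bibitem{Ko} G. Kokarev, Variational aspects of Laplace eigenvalues on Riemannian surfaces, \emph{Adv. Math.} 258 (2014).

\bibitem{Na} N. Nadirashvili, Isoperimetric inequality for the second eigenvalue of a sphere, \emph{J. Differential Geom.} 61 (2002).

\bibitem{Pe} R. Petrides, Maximization of the second conformal eigenvalue of spheres, \emph{Proc. Amer. Math. Soc.} 142 (2014).

\bibitem{Vi} D. Vinokurov, Geometric bounds for Steklov and weighted Neumann eigenvalues on Euclidean domains, preprint (2026).

\bibitem{We} H. F. Weinberger, An isoperimetric inequality for the $N$-dimensional free membrane problem, \emph{J. Rational Mech. Anal.} 5 (1956).

\bibitem{Ws} R. Weinstock, Inequalities for a classical eigenvalue problem, \emph{J. Rational Mech. Anal.} 3 (1954).

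\end{thebibliography}

\end{document}
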